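\documentclass[a4paper,11pt]{article}
\usepackage[mathscr]{eucal}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}^{\ddagger}}
\newcommand{\Kc}{\mathcal{K}^{\ddagger}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\title{Global dynamics above the ground state energy for the three-dimensional energy-critical Schr\"odinger equation without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the solutions of the focusing quintic Schr\"odinger equation in $\R^3$ whose energy is at most slightly larger than that of the ground state. No symmetry or decay is assumed. In each time direction a solution scatters, stays near the ground states, or blows up. The same holds for the combined power-type equation at small mass, that is, at high frequencies. The main step is a nonradial one-pass theorem, proved with a virial weight that solves a constrained optimal transport problem.
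\end{abstract}

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{nls}\tag{NLS}
i\partial_t\psi+\Delta\psi+F(\psi)=0,\qquad F(\psi):=\kappa|\psi|^{p-1}\psi+|\psi|^4\psi,\qquad x\in\R^3,
\end{equation}
where $\kappa\in\{0,1\}$ and $\frac73\le p<5$. For $\kappa=0$ it is the energy-critical equation, with energy space $\dot H^1$. For $\kappa=1$ it is the equation studied by Akahori, Ibrahim, Kikuchi and Nawa \cite{AIKN}, with energy space $H^1$. Solutions are continuous in the energy space and lie in $L^{10}_{t,x}$ on compact subintervals of their maximal interval $(T_{\min},T_{\max})$. They conserve the mass $\mathcal M(u):=\frac12\|u\|_2^2$ and the Hamiltonian
\[
\mathcal H(u):=\Hc(u)-\frac{\kappa}{p+1}\|u\|_{p+1}^{p+1},\qquad
\Hc(u):=\frac12\|\nabla u\|_2^2-\frac16\|u\|_6^6 .
\]
For $\kappa=0$ and finite variance, the virial identity reads
\[
\frac{d}{dt}\Im\int\bar\psi\,x\cdot\nabla\psi\,dx=2\Kc(\psi),\qquad \Kc(u):=\|\nabla u\|_2^2-\|u\|_6^6 .
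\]

The ground state $W(x):=(1+|x|^2/3)^{-1/2}$ solves $-\Delta W=W^5$ and is not in $L^2$. Its energy is $E_0:=\Hc(W)=\frac13\|\nabla W\|_2^2=\frac13\|W\|_6^6$. We set
\[
\mathscr O:=\Big\{e^{i\gamma}\lambda^{-\frac12}W\Big(\frac{\cdot-a}{\lambda}\Big):\gamma\in\R,\ \lambda>0,\ a\in\R^3\Big\},\qquad
d(u):=\operatorname{dist}_{\dot H^1}(u,\mathscr O),
\]
and call $\lambda$ the scale of an element of $\mathscr O$. We study the solutions satisfying
\begin{equation}\label{hyp}
\mathcal H(\psi)<E_0+\varepsilon,\qquad\text{and}\quad \mathcal M(\psi)<\varepsilon\ \text{ if }\kappa=1 .
\end{equation}

\begin{theorem}\label{main}
There is $R_*>0$ such that for every $R\in(0,R_*)$ there is $\varepsilon>0$ with the following property. Every solution of \eqref{nls} satisfying \eqref{hyp} has exactly one of the following behaviors as $t\to T_{\max}$.

\noindent{\rm (S)} Scattering: $T_{\max}=\infty$, and $e^{-it\Delta}\psi(t)$ converges in the energy space.

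\noindent{\rm (T)} Trapping: $d(\psi(t))\le R$ for all $t$ near $T_{\max}$.

\noindent{\rm (B)} Blowup: $d(\psi(t))\ge R_*$ and $\|\nabla\psi(t)\|_2>\|\nabla W\|_2$ for all $t$ near $T_{\max}$. Moreover, $T_{\max}<\infty$ if the mass is finite. If the mass is infinite, then $T_{\max}<\infty$ or $\|\nabla\psi(t)\|_2\to\infty$.

\noindent The same holds as $t\to T_{\min}$, so every such solution follows one of nine scenarios.
\end{theorem}

\begin{corollary}\label{cor}
Let $\kappa=0$, $\psi(0)\in H^1$, $\Hc(\psi)=E_0$ and $\|\nabla\psi(0)\|_2>\|\nabla W\|_2$. Then $\psi$ blows up in finite time in both directions.
\end{corollary}

\begin{remark}\rm
(1) The nine-set theorem of \cite{AIKN} concerns radial solutions near the action $m_\omega$ of a ground state $\Phi_\omega$ of low frequency $\omega$. High frequencies are left open there. Since $\omega\mathcal M(\Phi_\omega)<m_\omega\le E_0$, condition \eqref{hyp} covers all solutions with mass $\mathcal M(\Phi_\omega)$ and action below $m_\omega+\varepsilon$ once $\omega$ is large, with $\varepsilon$ independent of $\omega$. Here trapping refers to $\mathscr O$ and not to the orbit of $\Phi_\omega$.

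(2) We do not describe the trapped solutions further. They may concentrate in finite time; see \cite{Kim}. We do not exclude $T_{\max}=\infty$ in (B) for infinite mass, and the proof is specific to three dimensions.
\end{remark}

We recall earlier work for $\kappa=0$. Kenig and Merle \cite{KM} treated radial solutions with energy below $E_0$, and Duyckaerts and Merle \cite{DM} those with energy $E_0$. The latter found a solution $W^-$ which scatters as $t\to-\infty$ and tends to $W$ in $\dot H^1$ as $t\to\infty$. Nakanishi and Roy \cite{NR} went above $E_0$ for radial solutions, following Nakanishi and Schlag \cite{NS}. For the wave equation, the nonradial problem was treated in \cite{KNS}. For \eqref{nls}, symmetry was recently removed in the following two cases, both of which we use.

\begin{theorem}[Su--Zhao \cite{SZ}, Chen--Wang \cite{CW}]\label{known}
Let $\kappa=0$ and $\|\nabla\psi(0)\|_2<\|\nabla W\|_2$. If $\Hc(\psi)<E_0$, then $\psi\in L^{10}(\R\times\R^3)$. If $\Hc(\psi)=E_0$, then either $\psi\in L^{10}(\R\times\R^3)$, or $\psi=W^-$ up to the symmetries of the equation, time reversal included.
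\end{theorem}

For $\Hc(\psi)\le E_0$ and $\|\nabla\psi\|_2>\|\nabla W\|_2$, radial and finite-variance solutions are studied in \cite{MMYZZ}. The nonradial dynamics at and slightly above $E_0$ is posed as a problem in \cite{SZ}, and Theorem \ref{main} answers it.

The difficulty is to show that a solution which leaves $\mathscr O$ with $\|\nabla\psi\|_2>\|\nabla W\|_2$ cannot return. In \cite{AIKN,NR,NS} this comes from a truncated virial identity, whose error is controlled by the radial Sobolev inequality. Without symmetry, arbitrarily little mass outside the truncation can carry arbitrarily large potential energy.

Yang \cite{Y} and Liu and Yang \cite{LY} overcame this obstacle below the ground state for powers up to $\dot H^{1/2}$-critical. Their multiplier is a monotone function of a one-dimensional marginal of $|\psi|^2$, averaged over density levels. We use both of these ideas. Vector fields adapted to the clusters of a state go back to Graf \cite{Graf}.

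For the quintic power one-dimensional marginals do not suffice \cite[Remark 3.3]{LY}, and the weight has to live on a plane. We take a Kantorovich potential $\varphi$ constrained by $\Delta\varphi\le1$; related transport problems appear in \cite{KR}. It is only $C^{1,1}$, so we smooth it on each wave packet of $\psi$, in the spirit of the sharp G\aa rding inequality. The smoothing error depends only on $\nabla\Delta\varphi$, which vanishes where the density is high.

Section \ref{s2} collects properties of $W$. Section \ref{s3} reduces Theorem \ref{main} to the ejection lemma (Section \ref{s4}), the one-pass theorem (Section \ref{s6}) and a theorem on solutions away from $\mathscr O$ (Section \ref{s7}). The virial inequality is proved in Section \ref{s5}. The appendices contain a paraproduct estimate and the perturbation theory.

\medskip\noindent{\bf Notation.} Constants may depend on $p$; other dependences are indicated. $D^+$ is the upper right Dini derivative, and $d(t):=d(\psi(t))$. We put
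\[
\Z(u):=1+\|\nabla u\|_2^2+\|u\|_6^6,\qquad \varepsilon_1:=C\varepsilon^{(5-p)/4}\le1 .
\]
By interpolation between $L^2$ and $L^6$, \eqref{hyp} gives
\begin{equation}\label{small}
\Hc(\psi)\le E_0+\varepsilon_1\Z,\quad \kappa\|\psi\|_{p+1}^{p+1}\le\varepsilon_1\Z,\quad
\kappa\||\psi|^p\|_{6/5}\le\varepsilon_1\Z^{5/6},
\end{equation}
where $\Z=\Z(\psi(t))$. In particular $\|F(\psi)\|_{6/5}\lesssim\Z^{5/6}$. From now on $\psi$ always satisfies \eqref{hyp}.

\section{Properties of the ground state}\label{s2}

The sharp Sobolev inequality is $\|u\|_6^6\le\|\nabla W\|_2^{-4}\|\nabla u\|_2^6$.

\begin{lemma}\label{gap}
For every $\delta>0$ there is $c>0$ such that $d(u)\ge\delta$ and $\Hc(u)\le E_0+c\Z(u)$ imply $\big|\|\nabla u\|_2-\|\nabla W\|_2\big|\ge c$.
\end{lemma}
\begin{proof}
If $\|\nabla u_n\|_2\to\|\nabla W\|_2$ and $\limsup\Hc(u_n)\le E_0$, then $(u_n)$ is extremizing for the Sobolev inequality. Hence $d(u_n)\to0$; see \cite[Section 3]{DM}.
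\end{proof}

Our virial weight will be anisotropic, so we need the next lemma. Directional dilations are also used in \cite{SZ}.

\begin{lemma}\label{aniso}
Let $U\in\dot H^1$ satisfy $\Hc(U)\le E_0$ and $\Kc(U)<0$. Let $A$ be a real symmetric matrix with $0\le A\le2$ and $\tr A=3$. Then
\[
\int A\nabla U\cdot\nabla\bar U\,dx+\tfrac13\|U\|_6^6>4E_0 .
\]
\end{lemma}
\begin{proof}
Choose coordinates in which $A$ is diagonal. Put $a_i:=\|\partial_iU\|_2^2/E_0$, ordered increasingly, and $n:=\|U\|_6^6/(3E_0)$. The hypotheses say $\sum a_i\le2+n$ and $\sum a_i<3n$. The Sobolev inequality, applied after a volume-preserving diagonal dilation, gives $n\le a_1a_2a_3$. Thus $n<n^3$, so $n>1$.

With $s:=(a_1+a_2)/2$ we have $a_3\ge n/s^2$, hence $n(s^{-2}-1)\le2(1-s)$. This fails for $s<1$. Therefore $a_1+a_2\ge2$, $a_3\le n$, and $a_1\ge n/(a_2a_3)\ge1/n$. The left side of the claim is at least $E_0(2a_1+a_2+n)\ge E_0(2+n^{-1}+n)>4E_0$.
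\end{proof}

Let $L_+:=-\Delta-5W^4$ and $L_-:=-\Delta-W^4$. Let $G_1,\dots,G_5$ be the operators $i$, $\frac12+x\cdot\nabla$, $\partial_1$, $\partial_2$, $\partial_3$, and write $(\cdot,\cdot)$ for the real $L^2$ pairing. The Hessian of $\Hc$ at $W$ is
\[
\mathcal Q(\eta):=(L_+\Re\eta,\Re\eta)+(L_-\Im\eta,\Im\eta).
\]
On $\dot H^1$, $L_-\ge0$, $L_+$ has exactly one negative direction, and the kernel of $\mathcal Q$ is spanned by the $G_kW$ \cite{BE}. There are $e_0>0$ and nonzero real Schwartz functions with $L_+Y_1=-e_0Y_2$ and $L_-Y_2=e_0Y_1$ \cite{DM}. Hence
\begin{equation}\label{orth}
(G_kW,Y_2)=(G_kW,iY_1)=0 .
\end{equation}

Fix $\chi_l\in C_c^\infty$ with $(G_kW,\chi_l)=\delta_{kl}$. Since $(L_+Y_1,Y_1)=-(L_-Y_2,Y_2)<0$, the form $\mathcal Q$ is nonnegative on the $\mathcal Q$-orthogonal complement $\{(\eta,Y_2)=0\}$ of $Y_1$, and vanishes there only on its kernel. As $\mathcal Q$ is a compact perturbation of $\|\nabla\eta\|_2^2$, we obtain
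\begin{equation}\label{coer}
\mathcal Q(\eta)\ge c\|\nabla\eta\|_2^2-C(\eta,Y_2)^2\qquad\text{if }(\eta,\chi_l)=0\text{ for all }l .
\end{equation}

\section{Proof of Theorem \ref{main}}\label{s3}

Let $\delta_X$ and $C_0$ be the constants of the ejection lemma (Lemma \ref{eject}). The two key results are as follows.

\begin{theorem}[One-pass theorem]\label{onepass}
There is $R_*\in(0,\delta_X)$ with the following property. If $0<R\le R_*$ and $\varepsilon$ is small depending on $R$, then there are no times $t_1<t_0<t_2$ with $d(t_1)<R$, $d(t_0)>\delta_X$ and $d(t_2)<R$.
\end{theorem}

\begin{theorem}\label{away}
If $\varepsilon$ is small and $d(t)\ge R_*$ for all $t$ near $T_{\max}$, then {\rm (S)} or {\rm (B)} holds.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Put $R':=R/(2C_0)$. Choose $\varepsilon$ so that Theorem \ref{away} applies, and so that Lemma \ref{eject} and Theorem \ref{onepass} apply with both $R'$ and $R_*$.

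Suppose that $d(t_n)<R'$ for a sequence $t_n\uparrow T_{\max}$. By Theorem \ref{onepass}, $d\le\delta_X$ on $[t_1,T_{\max})$. On each excursion of $d$ above $R'$ after $t_1$, \eqref{e1} gives $d\le2C_0R'=R$. This is (T).

Otherwise $d\ge R'$ near $T_{\max}$. We cannot also have $d\le\delta_X$ near $T_{\max}$, since Lemma \ref{eject} would make $T_{\max}$ finite and then extend $\psi$ beyond it. So $d>\delta_X$ along a sequence tending to $T_{\max}$. By Theorem \ref{onepass}, $d\ge R_*$ near $T_{\max}$, and Theorem \ref{away} applies.

In case (S) the solution is forward global and bounded, and $\|\psi(t)\|_6\to0$. So the three cases exclude one another. Time reversal gives the statement at $T_{\min}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $W\notin L^2$, we have $d(t)>0$. By Lemma \ref{gap}, $\|\nabla\psi(t)\|_2^2>3E_0$ for all $t$. This excludes (S), in which $\|\nabla\psi(t)\|_2^2\to2E_0$. Here \eqref{hyp} holds for every $\varepsilon$, so if (B) fails, then $d(t)\to0$. By Lemma \ref{eject} the scale stays bounded below. Fatou's lemma and conservation of mass then give $W\in L^2$, which is false.
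\end{proof}

\section{Ejection lemma}\label{s4}

The argument of this section follows \cite{DM,NS}.

\begin{lemma}\label{eject}
There are $\delta_X\in(0,\frac12)$ and $C_0\ge1$ with the following property. Let $0<R<\delta_X$, let $\varepsilon$ be small depending on $R$, and suppose that $R\le d\le\delta_X$ on a compact interval $J$. Then there is $\lambda_J>0$ such that for all $t\le t'$ in $J$,
\begin{gather}
\max_{[t,t']}d+\lambda_J^{-2}\int_t^{t'}d\le C_0\big(d(t)+d(t')\big),\label{e1}\\
\Big|\log\frac{d(t')}{d(t)}\Big|\le C_0\big(1+\lambda_J^{-2}(t'-t)\big),\qquad |J|\le C_0\lambda_J^2\log\frac1R .\label{e2}
\end{gather}
Moreover, for $t\in J$, $\psi(t)$ is within $C_0d(t)$ of an element of $\mathscr O$ with scale in $[\lambda_J/2,2\lambda_J]$, we have $\|\psi(t)\|_{10}^{10}\gtrsim\lambda_J^{-2}$, and $t+\lambda_J^2<T_{\max}$.
\end{lemma}
\begin{proof}
For small $\delta_X$, the implicit function theorem gives $C^1$ parameters $\gamma,\lambda,a$ with
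\[
\psi(t,x)=e^{i\gamma}\lambda^{-\frac12}(W+\eta)\Big(t,\frac{x-a}\lambda\Big),\qquad(\eta,\chi_l)=0,\qquad\|\nabla\eta\|_2\sim d .
\]
Let $ds=\lambda^{-2}dt$, and take $\varepsilon_1\ll R^2$. By \eqref{small},
\[
\partial_s\eta=L_-\Im\eta-iL_+\Re\eta+\sum_km_kG_k(W+\eta)+O_{L^{6/5}}(d^2),
\]
where $m=(-\gamma_s,\lambda_s/\lambda,a_s/\lambda)$. Pairing with $\chi_l$ gives $|m|\lesssim d$. By \eqref{orth}, $\alpha:=(\eta,Y_2)$ and $\beta:=(\eta,iY_1)$ satisfy
\[
\alpha_s=e_0\beta+O(d^2),\qquad\beta_s=e_0\alpha+O(d^2).
\]

Since $\mathcal Q(\eta)\lesssim\varepsilon_1+d^3$, \eqref{coer} gives $|\alpha|\sim d$. Thus $\beta$ is monotone, $|\beta_s|\sim d$ and $|\beta|\lesssim d$. It follows that
\begin{equation}\label{e3}
\int_s^{s'}d\le C\big(d(s)+d(s')\big).
\end{equation}
In particular $\log\lambda$ varies by $O(\delta_X)$ on $J$, and we let $\lambda_J$ be the initial value of $\lambda$. The bound $|\alpha_s|\lesssim d\sim|\alpha|$ now gives \eqref{e1} and the first part of \eqref{e2}.

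If $d\le\delta$ at both ends of an $s$-interval of length at least $8C$, then by \eqref{e3} there are points within $4C$ of either end where $d\le\delta/2$. This can be repeated at most $\log_2(1/R)$ times, which bounds $|J|$.

The $L^{10}$ bound follows from H\"older's inequality on the ball $|x-a|\le\lambda$. The last claim follows from Lemma \ref{pert} with a stationary solution, if $\delta_X$ is small.
\end{proof}

\section{Virial inequality with a moving weight}\label{s5}

\subsection{The weight}

Fix $\sigma\in(0,1)$ and let $\mathbb T^2:=\R^2/\mathbb Z^2$. Let $\mathcal C$ be the set of continuous periodic functions $\varphi$ such that $\varphi+\frac\sigma2|y|^2$ is convex and $\Delta\varphi\le1$. Such functions are $C^{1,1}$, with $-\sigma\le\nabla^2\varphi\le1+\sigma$.

\begin{lemma}\label{weight}
To each $\nu\in L^1(\mathbb T^2)$ with $\nu\ge1$ and $\bar\nu:=\int_{\mathbb T^2}\nu\le2$ one can assign $\varphi_\nu\in\mathcal C$ so that the following hold.

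\noindent{\rm (i)} If $\bar\nu=\bar\nu'$, then
$\int_{\mathbb T^2}(\varphi_{\nu'}-\varphi_\nu)(\nu'-\nu)\le-\frac16\int_{\mathbb T^2}|\nabla\varphi_{\nu'}-\nabla\varphi_\nu|^2$.

\noindent{\rm (ii)} If $y_0\in\supp(1-\Delta\varphi_\nu)$, then $\int_{|y-y_0|<r}\nu\lesssim\sigma^{-2}r^2$ for all $r>0$.
\end{lemma}
\begin{proof}
For continuous periodic $\varphi$ put
\[
\varphi^c(y):=\min_{y'\in\R^2}\Big\{\varphi(y')+\frac\sigma2|y-y'|^2\Big\},\qquad
\mathcal J_\nu(\varphi):=\int_{\mathbb T^2}\varphi\nu-\bar\nu\int_{\mathbb T^2}\varphi^c .
\]
The functional is unchanged by adding constants, and $\mathcal C$ is compact modulo constants. Let $\varphi_\nu$ be a minimizer on $\mathcal C$ with mean zero. We use twice that a continuous infimum of functions with $\Delta\le1$ has $\Delta\le1$.

(i) For $\varphi_0,\varphi_1\in\mathcal C$ define
\[
\varphi_*(y):=\inf_h\Big\{\frac12\varphi_0(y+h)+\frac12\varphi_1(y-h)+\frac\sigma2|h|^2\Big\}.
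\]
After adding $\frac\sigma2|y|^2$, the expression in braces is convex in $(y,h)$. Hence $\varphi_*\in\mathcal C$. The parallelogram law gives $\varphi_*^c=\frac12(\varphi_0^c+\varphi_1^c)$, and Taylor's formula gives
\[
\varphi_*\le\tfrac12(\varphi_0+\varphi_1)-\tfrac1{24}|\nabla\varphi_0-\nabla\varphi_1|^2 .
\]
Take $\varphi_0=\varphi_\nu$ and $\varphi_1=\varphi_{\nu'}$. From $\mathcal J_\nu(\varphi_0)\le\mathcal J_\nu(\varphi_*)$ and $\nu\ge1$ we get
\[
\mathcal J_\nu(\varphi_1)-\mathcal J_\nu(\varphi_0)\ge\tfrac1{12}\int_{\mathbb T^2}|\nabla\varphi_1-\nabla\varphi_0|^2 .
\]
Exchange $\nu$ and $\nu'$ and add.

(ii) We may assume $r\le1/8$. Write $\varphi=\varphi_\nu$, $g=1-\Delta\varphi$ and $D=\{|y-y_0|<r\}$, so that $\int_Dg>0$. Solve $-\Delta h=g1_D$ in the doubled disk with zero boundary values, and extend $h$ by zero and periodically. Then $h\ge0$ and $-\Delta h\le g$. The Green function of the disk gives
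\begin{equation}\label{green}
\min_Dh\gtrsim\int_Dg,\qquad\int_{\mathbb T^2}h\lesssim r^2\int_Dg .
\end{equation}

For $0<s<1$, the function $\varphi_s:=\varphi-sh$ has $\Delta\varphi_s\le1$. Its semiconvex envelope is
\[
y\mapsto\inf\Big\{\sum_ib_i\Big(\varphi_s(y+v_i)+\frac\sigma2|v_i|^2\Big):b_i\ge0,\ \sum_i b_i=1,\ \sum_i b_iv_i=0\Big\}.
\]
It belongs to $\mathcal C$, lies below $\varphi_s$, and has the same transform $\varphi_s^c$. Hence $\mathcal J_\nu(\varphi)\le\mathcal J_\nu(\varphi_s)$, which implies
\[
\int_{\mathbb T^2}h\nu\le\frac2s\int_{\mathbb T^2}(\varphi^c-\varphi_s^c).
\]

If $y_s$ attains $\varphi_s^c(y)$, then $\varphi^c(y)-\varphi_s^c(y)\le sh(y_s)$. Any limit point $y'$ of $y_s$ as $s\to0$ attains $\varphi^c(y)$, so $y=y'+\sigma^{-1}\nabla\varphi(y')$. This map of $y'$ has Lipschitz constant at most $3/\sigma$. Fatou's lemma and the area formula give $\int h\nu\le18\sigma^{-2}\int h$. Now use \eqref{green}.
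\end{proof}

\subsection{The inequality}

Write $x=(y,x_3)\in\R^2\times\R$, and let $\iint$ denote integration in $dx\,d\tau$ over $\R^3\times(0,\infty)$. Put $u_\tau:=e^{\tau\Delta_y}u$ and
\[
Vu:=(u_\tau,\sqrt{2\tau}\,\nabla_yu_\tau),\qquad Qu:=2\sqrt\tau\,\nabla_y^2u_\tau .
\]
Products are summed over the components of $V$ or $Q$. Direct computation and Plancherel's theorem give
\begin{equation}\label{QV}
(\Delta_y-\partial_\tau)(\overline{Vu}\,Vv)=\overline{Qu}\,Qv,\qquad\iint\overline{Qu}\,Qv=\int\bar uv\,dx .
\end{equation}
Let $\mu_u$ be the measure on $\R^2\times(0,\infty)$ with density
\[
\int\big(|\nabla_yQu|^2+\tau^{-1}|Qu|^2+|\Delta_yVu|^2\big)\,dx_3 .
\]
Its total mass is $4\|\nabla_yu\|_2^2$.

For $w\in H^1$ and $\theta\in(0,1)$ define the marginal $\rho_w(y):=\int|w|^2dx_3$ and the region of low density
\[
\Omega_w:=\Big\{(y,\tau):\sup_{s\ge\tau}e^{s\Delta_y}\rho_w(y)\le\theta\Big\}.
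\]
A field $B(y,\tau)$ of real symmetric $2\times2$ matrices is \emph{adapted} to $w$ if $-\sigma\le B\le1+\sigma$ and if, whenever $(a,r^2)\notin\Omega_w$, there is a matrix $B_0$ with
\begin{equation}\label{adapt}
\tr B_0=1,\qquad|B(y,\tau)-B_0|\le C\frac{|y-a|}r\quad\text{for }|y-a|\le r,\ \tau\le r^2 .
\end{equation}
Here $C$ is a fixed large absolute constant. Set
\[
\T_3(w):=\sup_{B\text{ adapted}}\iint B\,\nabla_yQw\cdot\overline{\nabla_yQw}+\sigma\mu_w(\Omega_w).
\]
Define $\T_1,\T_2$ by permuting the coordinates, and let $\T:=\T_1+\T_2+\T_3$. This quantity depends on $\sigma$ and $\theta$. It is invariant under phase rotations, translations and $\dot H^1$ scaling, and it replaces $\|\nabla w\|_2^2$ in the virial identity.

\begin{proposition}\label{virial}
Let $J=[t_1,t_2]$, and let $\psi\in C(J;H^2)$ solve \eqref{nls}. Let $\zeta\in C(J;H^2)$ solve $i\partial_t\zeta+\Delta\zeta=0$, with $\|\nabla\zeta\|_2\le1$. Put $w:=\psi-\zeta$, and let $M>0$ satisfy
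\[
M\ge\|w(t_1)\|_2^2+2\int_J\|\zeta\|_6\|F(\psi)\|_{6/5}\,dt .
\]
Then there is a continuous function $P$ on $J$ such that
\begin{gather}
D^+P\le\T(w)-\|\psi\|_6^6+e\,\Z(\psi),\label{v1}\\
e:=C(\varepsilon_1+\|\nabla\zeta\|_2)+C_\sigma\big(\theta^{1/3}+\sqrt{M/\theta}\,\|\nabla^2\zeta\|_2\big).\notag
\end{gather}
Moreover, for $b=\Im(e^{i\gamma}w)$ with any $\gamma\in\R$,
\begin{equation}\label{v2}
|P|\le C_\sigma\theta^{-\frac12}M\|\nabla w\|_2,\qquad
|P|\le C_\sigma\sqrt M\big(\sqrt{M/\theta}\,\|\nabla b\|_2+\|b\|_2\big).
\end{equation}
\end{proposition}
\begin{proof}
It suffices to obtain $\T_3(w)-\frac13\|\psi\|_6^6$ in \eqref{v1} and sum over the three coordinate planes. Write $F=F(\psi)\in C(J;H^1\cap L^{6/5})$.

\medskip\noindent{\bf Step 1.} We construct the weights. With $j:=\int\Im(\bar w\nabla_yw)\,dx_3$,
\[
\partial_t\rho_w+2\operatorname{div}j=S:=2\int\Im(\bar\zeta F)\,dx_3 .
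\]
We remove the source by adding a reservoir of mass at rest:
\[
\tilde\rho(t):=\rho_w(t)+\int_{t_1}^tS_-+\int_t^{t_2}S_+ .
\]
Then $\tilde\rho\ge\rho_w$ and $\partial_t\tilde\rho+2\operatorname{div}j=0$. The integral of $\tilde\rho$ is constant and at most $M$.

Let $L,N\ge1$ be large, depending on $\sigma$, and put
\[
C_1:=CL\sigma^{-2},\qquad\theta_n:=2^{-n}\theta/C_1\quad(1\le n\le N),\qquad\ell:=\sqrt{M/\theta_N}.
\]
A superscript ``per'' denotes the sum of all translates by $\ell\mathbb Z^2$. Fix $n$ and set
\[
\nu(t,y):=1+\theta_n^{-1}\tilde\rho^{\,\rm per}(t,\ell y),\quad
\varphi(t,y):=\ell^2\varphi_{\nu(t)}(y/\ell),\quad X:=\nabla\varphi,\quad f:=\Delta\varphi .
\]
Then $\|X\|_\infty\lesssim\ell$ and $|f|\le2$. Write $\delta X=X(t')-X(t)$, and similarly for other quantities. Let $\|\delta X\|$ be the norm in $L^2([0,\ell]^2)$. Lemma \ref{weight}(i) becomes
\begin{equation}\label{mono}
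\int_t^{t'}\!\!\int_{\R^2}\delta X\cdot j\,dy\,ds=\frac12\int_{\R^2}\delta\varphi\,\delta\tilde\rho\,dy\le-\frac{\theta_n}{12}\|\delta X\|^2 .
\end{equation}
As $X$ is uniformly Lipschitz in $y$, it follows that $X\in C(J;L^\infty)$.

Put $\rho^*(t,y,\tau):=\sup_{s\ge\tau}e^{s\Delta_y}\rho_w^{\rm per}(t,y)$. It is continuous in $t$, uniformly in $(y,\tau)$, because $w\in C(J;H^2)$. Lemma \ref{weight}(ii), summed over dyadic annuli, gives
\begin{equation}\label{light}
\rho^*(t,y,\tau)\le C_1\theta_n\quad\text{if }\operatorname{dist}\big(y,\supp(1-f(t))\big)\le2\sqrt{L\tau}.
\end{equation}
Such points $(y,\tau)$ lie in $\Omega_w$. Letting $\tau\to0$ shows that $\rho_w\le\theta$ on $\supp(1-f)$.

\medskip\noindent{\bf Step 2.} We smooth the weight. Take a radial probability density $k\in C_c^\infty(\{|y|<1\})$, and put $k^*(y):=\frac12\int_{|y|}^\infty sk(s)\,ds$ and $\tilde k:=k+Lk^*$. For these kernels, a subscript $\tau$ denotes the $L^1$-preserving dilation by $\sqrt{L\tau}$. Then $\partial_\tau k_\tau=L\Delta k^*_\tau$.

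Integrate the first identity of \eqref{QV} against $k_\tau*X$, and use $\Delta X=\nabla f$. For $u,v\in H^1$ we get
\begin{equation}\label{id}
\iint(k_\tau*X)\cdot\overline{Qu}\,\nabla_yQv=\int X\cdot\bar u\nabla_yv\,dx+\iint(\nabla\tilde k_\tau*f)\cdot\overline{Vu}\,\nabla_yVv .
\end{equation}
The last integral is understood as improper in $\tau$. The boundary terms come from the $L^1$ limits of $\overline{Vu}\,\nabla_yVv$, which are $\bar u\nabla_yv$ at $\tau=0$ and zero at $\tau=\infty$.

Define
\[
\mathcal P(X,w):=\iint(k_\tau*X)\cdot\Im\big(\overline{Qw}\,\nabla_yQw\big).
\]
Let $P(t)$ be the average over $n$ of $\frac12\mathcal P(X(t),w(t))$. The first bound in \eqref{v2} follows from \eqref{QV} and $\|w\|_2^2\le M$. For the second, write $e^{i\gamma}w=a+ib$ and integrate by parts:
\[
\mathcal P(X,w)=\iint\big\{2(k_\tau*X)\cdot Qa\,\nabla_yQb+(k_\tau*f)\,Qa\,Qb\big\}.
\]

The field $B:=k_\tau*\nabla^2\varphi$ is adapted to $w$. Indeed, if $(a,r^2)\notin\Omega_w$, then $f=1$ on $\{|y-a|<2\sqrt Lr\}$ by \eqref{light}. There $\nabla^2\varphi$ is bounded and harmonic, with trace one. The mean value property and the interior gradient estimate give \eqref{adapt}.

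\medskip\noindent{\bf Step 3.} We differentiate with the weight frozen. Since $(i\partial_t+\Delta)Qw+QF=0$, the usual virial computation for each $\tau$ gives $\frac d{dt}\mathcal P(X,w(t))=\mathcal D(X,t)$ for fixed $X$, where
\begin{align*}
\mathcal D(X,t):={}&2\iint B\,\nabla_yQw\cdot\overline{\nabla_yQw}-\frac12\iint(\Delta k_\tau*f)|Qw|^2\\
&+\iint(k_\tau*X)\cdot\Re\big(\overline{Qw}\,\nabla_yQF-\overline{QF}\,\nabla_yQw\big).
\end{align*}
All integrals converge absolutely, because $|\Delta k_\tau*f|\lesssim(L\tau)^{-1}$. By dominated convergence, $\mathcal D$ is continuous when $t$ varies and $X$ varies uniformly with bounded Lipschitz constant.

Now take $X=X(t)$. By \eqref{light}, $\Delta k_\tau*f$ and $\nabla\tilde k_\tau*f$ vanish outside $\Omega_w$. So the second term is at most $CL^{-1}\mu_w(\Omega_w)$.

Apply \eqref{id} to the third term. By Lemma \ref{para}, the part containing $\nabla\tilde k_\tau*f$ is at most $C_L\theta^{1/3}\Z$. Since $w=\psi-\zeta$, the other part equals
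\[
-\int f\Big(\frac23|\psi|^6+\kappa\frac{p-1}{p+1}|\psi|^{p+1}\Big)dx+\Re\int\bar F\,(f\zeta+2X\cdot\nabla_y\zeta)\,dx .
\]
On $\supp(1-f)$ we have $\int|w|^6dx_3\le\rho_w^2\int|\partial_3w|^2dx_3\le\theta^2\int|\partial_3w|^2dx_3$. Hence $\int(1-f)|\psi|^6\lesssim\theta^2\Z+\|\zeta\|_6^6$. With \eqref{small} and Sobolev's inequality for $\zeta$ and $\nabla\zeta$, we conclude that
\begin{equation}\label{frozen}
\tfrac12\mathcal D(X(t),t)\le\iint B\,\nabla_yQw\cdot\overline{\nabla_yQw}+\frac CL\mu_w(\Omega_w)-\frac13\|\psi\|_6^6+e\Z .
\end{equation}

\medskip\noindent{\bf Step 4.} We estimate the effect of moving the weight. Let $t'=t+h$ with $h>0$, and put $X_s:=X(t)+h^{-1}(s-t)\delta X$. The increment of $\mathcal P(X,w)$ from $t$ to $t'$ is
\begin{equation}\label{incr}
\int_t^{t'}\mathcal D(X_s,s)\,ds+\frac1h\int_t^{t'}\mathcal P(\delta X,w(s))\,ds .
\end{equation}
The first term is $h\mathcal D(X(t),t)+o(h)$. By \eqref{id} and an integration by parts,
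\begin{equation}\label{mis}
\mathcal P(\delta X,w)=\int\delta X\cdot j\,dy-\iint(\tilde k_\tau*\delta f)\,\Im\big(\overline{Vw}\,\Delta_yVw\big).
\end{equation}

We use three facts about the last integral. First, Plancherel's theorem on the torus gives
\[
\int_0^\infty\|\tilde k_\tau*\delta f\|_{L^2([0,\ell]^2)}^2\,d\tau\lesssim L\|\delta X\|^2 .
\]
Second, $(\int|Vw|^2dx_3)^{\rm per}\lesssim e^{2\tau\Delta_y}\rho_w^{\rm per}\le\rho^*$. Third, $\delta f$ is supported in $\supp(1-f(t))\cup\supp(1-f(t'))$. So for small $h$, \eqref{light} shows that $\rho^*(t)\le2C_1\theta_n$ wherever $\tilde k_\tau*\delta f\ne0$.

By the Cauchy--Schwarz inequality, the last integral in \eqref{mis} is therefore at most $C\sqrt L\,\|\delta X\|(\mathcal E_n+o(1))^{1/2}$ in absolute value, uniformly for $s\in[t,t']$, where
\[
\mathcal E_n:=\int_{\{\rho^*(t)\le2C_1\theta_n\}}\rho^*(t)\,d\mu_{w(t)} .
\]
With \eqref{mono}, the second term of \eqref{incr} is at most
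\[
-\frac{\theta_n}{12h}\|\delta X\|^2+C\sqrt L\,\|\delta X\|(\mathcal E_n+o(1))^{1/2}\le\frac{CLh}{\theta_n}\mathcal E_n+o(h).
\]
Summing a geometric series and using $2C_1\theta_n\le\theta$, we get $\sum_n\mathcal E_n/\theta_n\le4C_1\mu_w(\Omega_w)$. After averaging over $n$ and adding \eqref{frozen}, the coefficient of $\mu_w(\Omega_w)$ is $C/L+CLC_1/N$. Choose $L$ and then $N$ so that it is at most $\sigma$. This proves \eqref{v1}.
\end{proof}

\subsection{Variational estimates}

Put $\Gamma_r:=\{|y|\le r,\ \tau\le r^2\}$. If $\int_{|x|\le r_0}|w|^2\ge m_0$ and $r\ge r_0$, then $e^{r^2\Delta_y}\rho_w\gtrsim m_0r^{-2}$ for $|y|\le r$. Hence
\begin{equation}\label{box}
\Gamma_r\cap\Omega_w=\emptyset\qquad\text{for }r_0\le r\le c\sqrt{m_0/\theta}.
\end{equation}

\begin{lemma}\label{far}
For every $\delta>0$ there is $c=c(\delta)\in(0,1)$ with the following property. Let $\sigma,\theta\le c$, and let $u\in\dot H^1$ and $w\in H^1$ satisfy
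\[
d(u)\ge\delta,\quad\|\nabla u\|_2\ge\|\nabla W\|_2,\quad\Hc(u)\le E_0+c\Z(u),\quad\|\nabla(w-u)\|_2\le c .
\]
Then $\T(w)-\|u\|_6^6\le-c\Z(u)$.
\end{lemma}
\begin{proof}
Suppose that $u_n,w_n,\sigma_n,\theta_n$ violate the claim with $c=c_n\to0$. Since $\T(w)\le(2+C\sigma)\|\nabla w\|_2^2$, we have
\[
3\|\nabla u_n\|_2^2-6E_0-o(\Z(u_n))\le\|u_n\|_6^6\le2\|\nabla u_n\|_2^2+o(\Z(u_n)).
\]
Thus $\Z(u_n)$ is bounded. Consequently
\begin{equation}\label{contra}
\limsup\Hc(w_n)\le E_0,\qquad\limsup\big(\|w_n\|_6^6-\T(w_n)\big)\le0 .
\end{equation}
By Lemma \ref{gap} and the identity $\Kc(u)=6\Hc(u)-2\|\nabla u\|_2^2$, also $\limsup\Kc(w_n)<0$.

Pass to a subsequence. The profile decomposition \cite{Gerard} gives weak limits $U^j$ of translates and $\dot H^1$ dilates of $w_n$ with
\[
\sum_j\|\nabla U^j\|_2^2\le\lim\|\nabla w_n\|_2^2,\qquad\sum_j\|U^j\|_6^6=\lim\|w_n\|_6^6 .
\]
So $\sum\Hc(U^j)\le E_0$ and $\sum\Kc(U^j)<0$. Some profile $U$ then has $\Hc(U)\le E_0$ and $\Kc(U)<0$. Indeed, any profile of negative energy will do. If there is none, every profile has energy at most $E_0$, and we take one with $\Kc<0$. By invariance we may assume that $w_n\rightharpoonup U$.

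Choose adapted fields $B_n$ attaining the supremum in $\T_3(w_n)$ up to $o(1)$. Since $U\ne0$ and $\theta_n\to0$, \eqref{box} holds with radii $r_n\to\infty$. By \eqref{adapt}, along a subsequence $B_n$ converges uniformly on each $\Gamma_r$ to a constant matrix $B$ with $0\le B\le1$ and $\tr B=1$. By \eqref{QV},
\[
\|\nabla_yw_n\|_2^2-\T_3(w_n)=\iint(1+\sigma_n-B_n)\nabla_yQw_n\cdot\overline{\nabla_yQw_n}+o(1).
\]
The integrand is nonnegative. Restrict to $\Gamma_r$, use weak lower semicontinuity, and let $r\to\infty$. The lower limit is at least $\int(1-B)\nabla_yU\cdot\nabla_y\bar U$. Summing over the three planes gives
\[
\liminf\big(2\|\nabla w_n\|_2^2-\T(w_n)\big)\ge\int A\nabla U\cdot\nabla\bar U,\qquad0\le A\le2,\quad\tr A=3 .
\]
Finally,
\[
\|w_n\|_6^6-\T(w_n)=\big(2\|\nabla w_n\|_2^2-\T(w_n)\big)+\tfrac13\|w_n\|_6^6-4\Hc(w_n).
\]
By Lemma \ref{aniso}, the right side has a positive lower limit. This contradicts \eqref{contra}.
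\end{proof}

Near $\mathscr O$ we need an error that is a power of $\theta$ and does not depend on $\sigma$.

\begin{lemma}\label{near}
If $w\in H^1$ and $d(w),\theta$ are small, then $\T(w)\le\|W\|_6^6+C\big(d(w)+\theta^{1/4}\big)$, uniformly in $\sigma\in(0,1)$.
\end{lemma}
\begin{proof}
By invariance we may assume $\|\nabla(w-W)\|_2\le2d(w)$. Then \eqref{box} holds with $r=c\theta^{-1/2}$.

With $\varrho:=1+|x|+\sqrt\tau$ we have $|\nabla_y^mW_\tau(x)|\lesssim\varrho^{-1-m}$ for $m\le3$. To see this for large $\varrho$, split $W$ by a smooth cutoff at radius $\varrho/4$. Put the derivatives on the outer piece itself, and on the heat kernel for the inner piece, whose integral over any plane is $O(\varrho)$. The integrand defining $\mu_W$ is therefore $O(\varrho^{-6})$, and $\mu_W(\Gamma_K^c)\lesssim K^{-1}$.

It follows that $\mu_w(\Omega_w)\lesssim d(w)^2+r^{-1}$. If $B$ is adapted, then $|B-B_0|\lesssim r^{-1/2}$ on $\Gamma_{\sqrt r}$, with $\tr B_0=1$. Hence
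\[
\iint B\,\nabla_yQw\cdot\overline{\nabla_yQw}\le\int B_0\nabla_yW\cdot\nabla_yW\,dx+C\big(d(w)+r^{-1/2}\big).
\]
As $W$ is radial, the integral on the right is $\frac13\|\nabla W\|_2^2=\frac13\|W\|_6^6$. Sum over the three planes.
\end{proof}

To make Proposition \ref{virial} independent of the mass, we remove low frequencies. For $\Lambda>0$ put
\[
[u]_\Lambda:=\|\nabla e^{\Lambda^2\Delta}u\|_2+\Lambda\|\nabla^2e^{\Lambda^2\Delta}u\|_2+\Lambda^{-1}\|u-e^{\Lambda^2\Delta}u\|_2 .
\]
By Plancherel's theorem, $[u]_\Lambda\lesssim\|\nabla u\|_2$, and $[u]_\Lambda\to0$ as $\Lambda\to\infty$ for each $u\in\dot H^1$. Since $|\widehat W(\xi)|\lesssim|\xi|^{-2}$,
\begin{equation}\label{lowW}
[u]_\Lambda\lesssim(\lambda/\Lambda)^{1/2}\qquad\text{if }u\in\mathscr O\text{ has scale }\lambda .
\end{equation}
When $[\psi(t_1)]_\Lambda\le1$, we may take in Proposition \ref{virial}
\begin{equation}\label{choice}
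\begin{gathered}
\zeta(t):=e^{i(t-t_1)\Delta}e^{\Lambda^2\Delta}\psi(t_1),\qquad\mathcal I:=\int_J\Z\,dt,\\
M\ge C\big([\psi(t_1)]_\Lambda^2\Lambda^2+[\psi(t_1)]_\Lambda\mathcal I\big).
\end{gathered}
\end{equation}

\section{One-pass theorem}\label{s6}

We first draw a consequence of Theorem \ref{known}.

\begin{lemma}\label{plus}
For every $\delta>0$ there is $K(\delta)$ such that the following holds for $\varepsilon$ small depending on $\delta$. If $d(0)\ge\delta$ and $\|\nabla\psi(0)\|_2<\|\nabla W\|_2$, then at least one of the following holds.

\noindent{\rm (a)} $\psi$ scatters forward, and $\|\psi\|_{L^{10}([0,\infty)\times\R^3)}\le K(\delta)$.

\noindent{\rm (b)} $\|\psi\|_{L^{10}((-\infty,0]\times\R^3)}\le K(\delta)$, and $d(t)<\delta$ for some $t>0$.
\end{lemma}
\begin{proof}
Take counterexamples $\psi_n$ with $\varepsilon_n\to0$ and $K_n\to\infty$. By Lemma \ref{gap}, $\|\nabla\psi_n(0)\|_2\le\|\nabla W\|_2-c$. Apply to $\psi_n(0)$ the nonlinear profile decomposition for $\kappa=0$ \cite{KM,KV}. The energies and the squared $\dot H^1$ norms decouple. Since $\Hc(u)\ge\frac13\|\nabla u\|_2^2$ when $\|\nabla u\|_2\le\|\nabla W\|_2$, every nonlinear profile satisfies the hypotheses of Theorem \ref{known}.

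If all profiles lie in $L^{10}(\R\times\R^3)$, then the solutions for $\kappa=0$ with data $\psi_n(0)$ are bounded in that space and in $L^\infty_t\dot H^1$ for large $n$. Lemma \ref{pert} gives (a).

Otherwise one profile $U$ is $W^-$ or its time reversal, up to symmetries. It carries all the energy. So $\psi_n(0)$ is within $o(1)$ in $\dot H^1$ of a translate and dilate of $U(s_n)$, where $s_n$ is bounded or tends to the end at which $U$ scatters.

If $U$ scatters forward, Lemma \ref{pert} gives (a). If it scatters backward, choose $s_*>\sup s_n$ with $d(U(s_*))<\delta/2$. Lemma \ref{pert}, applied to $U$ on $(-\infty,s_*]$, gives (b). Each case is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onepass}]
Suppose that such times exist. All the inequalities are strict, so we may assume $\psi\in C([t_1,t_2];H^2)$ by Appendix \ref{appB}. Shrinking $J=[t_1,t_2]$, we may also assume
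\[
d(t_1)=d(t_2)=R,\qquad d\ge R\text{ on }J,\qquad d(t_0)>\delta_X .
\]
By Lemma \ref{gap}, $\|\nabla\psi\|_2-\|\nabla W\|_2$ has one sign on $J$.

Suppose first that it is negative. By \eqref{e2} and the $L^{10}$ bound in Lemma \ref{eject}, the integral of $|\psi|^{10}$ over each of $[t_1,t_0]\times\R^3$ and $[t_0,t_2]\times\R^3$ is at least $c\log(1/R)-C$. For small $R$, this contradicts Lemma \ref{plus} at time $t_0$ with $\delta=\delta_X$.

From now on $\|\nabla\psi\|_2>\|\nabla W\|_2$ on $J$.

\medskip\noindent{\bf Step 1.} We fix constants and count the time spent near $\mathscr O$. Put $\delta_1:=e^{-2C_0}\delta_X$ and $c_1:=c(\delta_1)$, with $c(\cdot)$ from Lemma \ref{far}. Let $\delta_*\le\delta_1$ be a small multiple of $c_1$, specified in Step 3, and put
\[
\sigma:=c_2:=\min\{c_1,c(\delta_*)\}.
\]
None of these depends on $R$. We assume $R<\delta_*$.

A \emph{visit} is a component $J'$ of $\{t\in J:d<\delta_X\}$ on which $d$ takes a value below $\delta_*$. Lemma \ref{eject} applies on its closure, and $d=\delta_X$ at one of its ends. By \eqref{e2}, $J'$ contains an interval of length $\lambda_{J'}^2$ on which $d\ge\delta_1$. Hence
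\begin{equation}\label{vis1}
\sum_{J'}\lambda_{J'}^2\le|\{d\ge\delta_1\}|,\qquad
\mathcal I:=\int_J\Z\,dt\lesssim\log\frac1R\int_{\{d\ge\delta_*\}}\Z\,dt .
\end{equation}
The second inequality uses the bound on $|J'|$ in \eqref{e2}. Applying \eqref{e1} between the first and last times of each visit at which $d\le\delta_*$, we also get
\begin{equation}\label{vis2}
\int_{\{d<\delta_*\}}d(t)\,dt\le2C_0\delta_*\,|\{d\ge\delta_1\}| .
\end{equation}

\medskip\noindent{\bf Step 2.} We choose the virial functional and estimate it at $t_1$ and $t_2$. Let
\[
\Lambda^2:=\mathcal I/R,\qquad\theta:=R^{1/2}.
\]
For the visit $J'$ containing $t_1$ we have $\lambda_{J'}^2\le\mathcal I=R\Lambda^2$. So $[\psi(t_1)]_\Lambda\lesssim R^{1/4}$ by \eqref{lowW}. We apply Proposition \ref{virial} with \eqref{choice} and $M=CR^{1/2}\Lambda^2$. Then $\sqrt{M/\theta}\lesssim\Lambda$, and $e\le C_\sigma R^{1/6}$ if $\varepsilon_1\le R$.

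Let $t\in\{t_1,t_2\}$. By Duhamel's formula,
\[
w(t)=(1-e^{\Lambda^2\Delta})\psi(t)+q,\qquad q:=i\int_{t_1}^te^{i(t-s)\Delta}e^{\Lambda^2\Delta}F(\psi(s))\,ds .
\]
The $L^{6/5}$--$L^2$ bounds for the heat flow give
\[
\Lambda^{-1}\|q\|_2+\|\nabla q\|_2\lesssim\Lambda^{-2}\mathcal I=R .
\]
Since $W$ is real and $d(t)=R$, there is $\gamma$ with $\|\nabla\Im(e^{i\gamma}\psi(t))\|_2\le2R$. So $b=\Im(e^{i\gamma}w(t))$ satisfies $\Lambda^{-1}\|b\|_2+\|\nabla b\|_2\lesssim R$. By \eqref{v2},
\begin{equation}\label{ends}
|P(t_1)|+|P(t_2)|\le C_\sigma\sqrt M\,\Lambda R\le C_\sigma R^{1/4}\mathcal I .
\end{equation}

\medskip\noindent{\bf Step 3.} We integrate \eqref{v1}. We have $\|\nabla(w-\psi)\|_2\lesssim R^{1/4}$ on $J$. For small $R$, Lemmas \ref{far} and \ref{near} give
\[
\T(w)-\|\psi\|_6^6\le
\begin{cases}
-\frac12c_2\Z-\frac12c_11_{\{d\ge\delta_1\}}&\text{if }d\ge\delta_*,\\[2pt]
C_2\,(d+R^{1/8})&\text{if }d<\delta_*,
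\end{cases}
\]
where $C_2$ is an absolute constant. Choose $\delta_*$ so that Lemma \ref{near} applies and $2C_0C_2\delta_*\le\frac12c_1$. By \eqref{vis2}, the integral of the term $C_2d$ is then absorbed by the term containing $c_1$. From \eqref{v1}, \eqref{vis1} and \eqref{ends} we obtain
\[
-C_\sigma R^{1/4}\mathcal I\le P(t_2)-P(t_1)\le-\frac{c\,c_2}{\log(1/R)}\,\mathcal I+C_\sigma R^{1/8}\mathcal I .
\]
This is impossible for small $R$.
\end{proof}

\section{Proof of Theorem \ref{away}}\label{s7}

We may assume that $d\ge R_*$ on $[0,T_{\max})$. By Lemma \ref{gap}, $\|\nabla\psi\|_2-\|\nabla W\|_2$ has one sign there. If it is negative, apply Lemma \ref{plus} with $\delta=R_*$. Alternative (b) is excluded, so $\psi$ scatters.

Suppose that it is positive. Put $\sigma:=c_3:=c(R_*/2)$. Choose $\theta\le c_3$ and $\varepsilon$ so small that $\varepsilon_1\le c_3$ and $C\varepsilon_1+C_\sigma\theta^{1/3}\le c_3/4$ in \eqref{v1}. Let $0<T<T_{\max}$ and $J=[0,T]$. The bounds \eqref{life} and \eqref{grow} below are stable under approximation, so we may prove them for $H^2$ solutions with $d\ge R_*/2$ on $J$.

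\medskip\noindent{\bf Finite mass.} Take $\zeta=0$ and $M=\|\psi\|_2^2$. Proposition \ref{virial} and Lemma \ref{far} give
\[
D^+P\le-\frac{c_3}2\Z\le-\frac{c_3}2\Big(1+\frac{P^2}{(CM)^2}\Big).
\]
Thus $CM\arctan(P/CM)+c_3t/2$ is nonincreasing, and
\begin{equation}\label{life}
T\le C\|\psi\|_2^2 .
\end{equation}
Hence $T_{\max}<\infty$.

\medskip\noindent{\bf Infinite mass.} Suppose that $T_{\max}=\infty$. Use \eqref{choice} with $\Lambda^2=\mathcal I\ge T$. Then $\delta_T:=[\psi(0)]_\Lambda\to0$ as $T\to\infty$. For large $T$ we may take $M=C\delta_T\mathcal I$, and then $e\le c_3/2$ and Lemma \ref{far} applies. Integrating \eqref{v1} and using \eqref{v2}, we get
\begin{equation}\label{grow}
\frac{c_3}2\,\mathcal I\le C\delta_T\,\mathcal I\,\big(1+\|\nabla\psi(0)\|_2+\|\nabla\psi(T)\|_2\big).
\end{equation}
Therefore $\|\nabla\psi(T)\|_2\to\infty$. In both cases (B) holds. \qed

\appendix
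\section{A paraproduct estimate}

The Carleson norm of a measure on $\R^2\times(0,\infty)$ is the supremum of $r^{-2}$ times the measure of a box $\{|y-a|<r,\ \tau<r^2\}$. For a function $h(y,\tau)$ put
\[
\mathcal Nh(y):=\sup_{|y'-y|<\sqrt\tau}|h(y',\tau)|,\qquad
\mathcal Ah(y)^2:=\int_{|y'-y|<\sqrt\tau}|h(y',\tau)|^2\frac{dy'd\tau}{\tau^2}.
\]
We use the following standard facts \cite{CMS,Stein}.
\begin{itemize}
\item If a measure $m$ has Carleson norm at most one, then $\int|h|\,dm\lesssim\int\mathcal Nh\,dy$.
\item If $\alpha^2dy\,d\tau/\tau$ has Carleson norm at most one, then $\int|\alpha h|\,dy\,d\tau/\tau\lesssim\int\mathcal Ah\,dy$.
\item Let $h$ be the convolution of $g$ with the dilation by $\sqrt\tau$ of a Schwartz function. Then $\mathcal Nh$ is bounded by a multiple of the Hardy--Littlewood maximal function of $g$. If the kernel has mean zero, then $\|\mathcal Ah\|_q\lesssim\|g\|_q$ for $1<q<\infty$, and $|h|^2dy\,d\tau/\tau$ has Carleson norm $O(\|g\|_\infty^2)$.
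\end{itemize}

\begin{lemma}\label{para}
Suppose that $|f|\le2$ and that $\nabla\tilde k_\tau*f$ vanishes outside $\Omega_w$. Then
\[
\iint|\nabla\tilde k_\tau*f|\,\big(|Vw||\nabla_yVF|+|VF||\nabla_yVw|\big)\le C_L\theta^{1/3}\|\partial_3w\|_2^{1/3}\|F\|_{6/5}.
\]
\end{lemma}
\begin{proof}
Constants here depend on $L$. Let $|\cdot|_q$ be the norm of $L^q(dx_3)$, so that $|v|_6\lesssim|v|_2^{2/3}|\partial_3v|_2^{1/3}$. Put $\alpha:=\sqrt\tau\,|\nabla\tilde k_\tau*f|$. Then $\alpha^2dy\,d\tau/\tau$ has bounded Carleson norm.

On $\Omega_w$ we have $|Vw|_2^2\lesssim\theta$. By the maximal theorem,
\[
\big\|\mathcal N(1_{\Omega_w}|Vw|_6)\big\|_{L^6_y}\lesssim\theta^{1/3}\|\partial_3w\|_2^{1/3}.
\]
By Minkowski's inequality (note that $6/5\le2$) and the square function bound for each $x_3$,
\[
\big\|\mathcal A(|\sqrt\tau\,\nabla_yVF|_{6/5})\big\|_{L^{6/5}_y}\lesssim\|F\|_{6/5}.
\]
Since $\mathcal A(h_1h_2)\le\mathcal Nh_1\,\mathcal Ah_2$, the second fact above bounds the first term.

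For the second term put $\beta:=1_{\Omega_w}|\sqrt\tau\,\nabla_yVw|_2$. We claim that $\beta^2dy\,d\tau/\tau$ has Carleson norm $O(\theta)$. If the box with center $a$ and size $r$ meets $\Omega_w$, then $\int_{|y-a|<r'}\rho_w\lesssim\theta r'^2$ for all $r'\ge r$. By Plancherel's theorem, the part of $w$ in $|y-a|<2r$ contributes $O(\theta r^2)$ to the measure of the box. The remaining part contributes $O(\sqrt{\theta\tau}/r)$ to $\beta$ pointwise in the box. This proves the claim.

By H\"older's inequality, $m:=\alpha^{6/5}\beta^{4/5}dy\,d\tau/\tau$ has Carleson norm $O(\theta^{2/5})$. The second term is bounded by a multiple of
\[
\Big(\int|VF|_{6/5}^{6/5}\,dm\Big)^{5/6}\Big(\iint|\nabla_yV\partial_3w|^2\Big)^{1/6}
\lesssim\theta^{1/3}\|F\|_{6/5}\|\partial_3w\|_2^{1/3},
\]
by the first fact, the maximal theorem in $L^{6/5}_y$, and Plancherel's theorem.
\end{proof}

\section{Perturbation theory}\label{appB}

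\begin{lemma}\label{pert}
Let $u$ solve \eqref{nls} with $\kappa=0$ on an interval $J\ni0$, with norm at most $K$ in $L_t^\infty\dot H^1\cap L^{10}_{t,x}$, and let $\delta>0$. Suppose that $\|\nabla(\psi(0)-u(0))\|_2$ and $\varepsilon$ are small depending on $K$ and $\delta$. Then $\psi$ exists on $J$, and $\psi-u$ has norm at most $\delta$ in the same space. If $\sup J=\infty$, then $\psi$ scatters forward.
\end{lemma}
\begin{proof}
For $\kappa=0$ this is the stability theorem \cite{KM,KV}. For $\kappa=1$, apply that theorem to the quintic solution $v$ with $v(0)=\psi(0)$. Strichartz estimates give $\|\nabla v\|_{L^{10/3}_{t,x}}\le C_K$ and $\|v\|_{L^{10/3}_{t,x}}\le C_K\sqrt\varepsilon$. Since $\frac{10}3\le\frac52(p-1)<10$, the error
\[
\|\langle\nabla\rangle(|v|^{p-1}v)\|_{L^{10/7}_{t,x}}\lesssim\|v\|_{L_{t,x}^{5(p-1)/2}}^{p-1}\|\langle\nabla\rangle v\|_{L^{10/3}_{t,x}}
\]
tends to zero with $\varepsilon$. By the long-time perturbation lemma of \cite[Appendix E]{AIKN}, $\langle\nabla\rangle(\psi-v)$ is then small in all Strichartz norms on $J$.
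\end{proof}

On a compact interval, any solution is a uniform limit in the energy space of solutions with $H^2$ data, by continuous dependence. These remain in $H^2$ by Strichartz estimates and the Gagliardo--Nirenberg bound
\[
\|\nabla^2(|\psi|^{q-1}\psi)\|_{L^{10/7}_{t,x}}\lesssim\|\psi\|_{L_{t,x}^{5(q-1)/2}}^{q-1}\|\nabla^2\psi\|_{L^{10/3}_{t,x}},\qquad q\in\{p,5\}.
\]

\end{document}
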